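\documentclass[a4paper,11pt]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Haus}{\mathcal{H}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Entropy dissipation in multi-dimensional conservation laws: concentration on shocks and Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bounded entropy solutions of a nonlinear scalar conservation law in $d$ space dimensions need not have bounded variation, yet they possess a rectifiable jump set of codimension one. Whether all entropy is dissipated on this set is a question that goes back to De Lellis, Otto and Westdickenberg. The answer is known to be positive for $d=1$. We prove that it is positive for $d=2$, for every $C^4$ flux whose Wronskian is non-zero almost everywhere. Under the corresponding assumption in any dimension, we show that the dissipation is concentrated on a set of Hausdorff dimension at most $d$ in space-time, and hence is singular. The proof views the subgraph of the solution as a function of position and direction. Commutators of the transport derivative with the derivative in the direction variable yield spatial regularity, which in turn controls the remainder in Kruzhkov's doubling of variables.
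\end{abstract}

\section{Introduction}

Scalar conservation laws are the simplest models of nonlinear wave propagation. Their solutions develop shocks in finite time, and the relevant weak solution is selected by requiring that every convex entropy be dissipated~\cite{kruzhkov}. For solutions of bounded variation, the chain rule shows that dissipation takes place only at the shocks. In several space dimensions, however, bounded initial data generally do not produce such solutions. The nonlinearity provides only a fraction of a derivative~\cite{lpt}, too little to justify a chain rule.

Much of the structure of a $BV$ function nevertheless survives. De Lellis, Otto and Westdickenberg~\cite{dow} found a rectifiable set $J$ of codimension one on which the solution has one-sided traces, and off which it has vanishing mean oscillation. They left open whether the dissipation is concentrated on $J$; see also~\cite{cow}. The alternative is a diffuse dissipation of the kind expected in turbulent flows, produced by oscillations on ever smaller scales and carried by a fractal set or a set of positive volume.

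In one space dimension, concentration was proved in~\cite{delellis-riviere} under a condition on the inflection points of the flux, and in~\cite{bianchini-marconi} for all smooth fluxes. For Burgers' equation it even holds without a sign condition on the dissipation~\cite{marconi}. These arguments depend on the ordering of the real line. In higher dimensions, continuous entropy solutions do not dissipate~\cite{bbm}, and Silvestre~\cite{silvestre} showed that solutions are continuous outside $J$ and do not dissipate outside its closure. Since $J$ can be dense, this does not decide the question. To our knowledge, it was not known for any $d\ge2$ whether the dissipation must be singular with respect to Lebesgue measure.

One ingredient of our proof resembles an idea that Hohage and R\"ugge~\cite{hohage-ruegge} used in Diffusion MRI. They consider functions of a position and a direction, and control only the derivative \emph{along} that direction and the derivative \emph{with respect to} it. The commutator of the two supplies the missing spatial derivatives. This gives a fractional Sobolev embedding, and the resulting compactness turns a general stability estimate into a convergence theorem. The commutator mechanism goes back to H\"ormander~\cite{hormander} and is closely related to velocity averaging~\cite{dlm,bouchut}. An entropy solution $u$ fits this pattern through the indicator function $f(x,v)$ of its subgraph. The level $v$ labels a characteristic direction, $\partial_vf$ records where $u$ takes the value $v$, and the derivative of $f$ along the characteristic is determined by the dissipation.

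We use the kinetic formulation to prove concentration on $J$ for $d=2$ (Theorem~\ref{thm:main}), and concentration on a set of codimension one for every $d$ (Theorem~\ref{thm:dimension}). The stability estimate is now Kruzhkov's. Combined with fractional regularity, it shows that near a typical dissipating point the solution \emph{avoids} the levels at which it dissipates. On such a gap of levels $\partial_vf$ nearly vanishes, so the commutators control the full gradient of $f$ by the dissipation. This forces the density of a shock. For $d=2$ the gap then persists on all smaller scales.

In \S\ref{sec:kinetic} we set up the kinetic formulation and the scaling adapted to the commutators. The stability estimate is the subject of \S\ref{sec:doubling}, and the regularity estimates are derived in \S\ref{sec:properties}. Both theorems are proved in \S\ref{sec:concentration}. The examples in \S\ref{sec:examples} illustrate the role of the hypotheses.

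\section{Kinetic formulation}
\label{sec:kinetic}

Let $n=d+1$ and write $x=(x_0,\dots,x_d)$, where $x_0$ is time. We fix a flux $A\in C^{d+2}(\R;\R^n)$ with $A_0(v)=v$, and put $a=A'$. A function $u\in L^\infty(\Omega)$ on an open set $\Omega\subset\R^n$ is an entropy solution if $\dive A(u)=0$ and, for every $v\in\R$,
\begin{equation}\label{eq:mu}
  \mu_v:=-\dive\bigl(\one_{u>v}(A(u)-A(v))\bigr)=-\dive\bigl(\one_{u<v}(A(v)-A(u))\bigr)
\end{equation}
is a non-negative measure. Note that $\mu_v$ vanishes on any open set on which $u\le v$ or $u\ge v$. With $f(x,v)=\one_{u(x)>v}$ and $m=\mu_v(dx)\,dv$, differentiating~\eqref{eq:mu} in $v$ gives the kinetic equation~\cite{lpt}
\begin{equation}\label{eq:kinetic}
  a(v)\cdot\nabla f=\partial_v m.
\end{equation}
The \emph{dissipation measure} is $\mu=\int\mu_v\,dv$, and the \emph{jump set} is
\[
  J=\Bigl\{x\in\Omega:\ \limsup_{r\to0}r^{-d}\mu(x+B_r)>0\Bigr\},
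\]
where $B_r$ is the open ball of radius $r$ about the origin.

The iterated commutators of $\partial_v$ with the transport derivative are
\begin{equation}\label{eq:commutators}
  [\partial_v,\,a^{(k)}(v)\cdot\nabla]=a^{(k+1)}(v)\cdot\nabla .
\end{equation}
Our assumption of nonlinearity is that the first $d$ of them, together with the transport derivative, span space-time:
\begin{equation}\label{eq:W}
  W(v):=\det\bigl(a(v),a'(v),\dots,a^{(d)}(v)\bigr)\ne0\qquad\text{for almost every }v.
\end{equation}
This covers all $C^\infty$ fluxes satisfying the usual condition of~\cite{lpt}, namely $|\{v:|a(v)\cdot\xi|\le\delta\}|\le C\delta^\theta$ locally in $v$, for some $\theta>0$ and all unit vectors $\xi$. Indeed, no function $a\cdot\xi$ then has a zero of infinite order, so the zeros of $W$ are isolated. In turn, \eqref{eq:W} implies that every set $\{v:a(v)\cdot\xi=0\}$ is null. Under this condition it is shown in~\cite{dow} that $J$ is countably $d$-rectifiable and that $u$ has strong traces $u^\pm$ at $\Haus^d$-almost every point of $J$. We need this only for Corollary~\ref{cor:chain}.

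A number is called dyadic if it equals $2^{-k}$ for an integer $k\ge0$. For $T>0$ and $0<\lambda\le1$ let
\[
  D_\lambda=\diag(1,\lambda,\dots,\lambda^d),\qquad X_{T,\lambda}=TD_\lambda B_1,\qquad
  u_{x,T,\lambda}(y)=\lambda^{-1}u(x+TD_\lambda y).
\]
This is the scaling of the multi-dimensional Burgers equation, used also in~\cite{silvestre}. The function $u_{x,T,\lambda}$ is an entropy solution for the flux with derivative $a_\lambda(w)=D_\lambda^{-1}a(\lambda w)$. Its measures~\eqref{eq:mu} are
\begin{equation}\label{eq:scaling}
  \tilde\mu_w(E)=Z^{-1}\mu_{\lambda w}(x+TD_\lambda E),\qquad Z=\lambda T^d\det D_\lambda .
\end{equation}

\begin{definition}
Let $\gamma(v)=(1,v,\dots,v^d)$ and let $\varepsilon_0>0$ be a small constant depending on $d$. The flux is \textbf{admissible} if $a_0\equiv1$, if $a-\gamma$ and its first $d$ derivatives vanish at $0$, and if $|a^{(d+1)}|\le\varepsilon_0$ on $[-2,2]$. An entropy solution is \textbf{normalized} if its flux is admissible and $|u|\le1$ on $B_1$.
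\end{definition}

Admissibility passes from $a$ to $a_\lambda$. If $W(v_0)\ne0$, it can be achieved with $v_0$ as the zero level: subtract $v_0$ from $u$, map the vectors $a^{(k)}(v_0)/k!$ linearly to the coordinate vectors, and rescale with a small $\lambda$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $d$.

Fix $\varphi\in C_c^\infty(B_1)$ with $0\le\varphi\le1$ and $\varphi=1$ on $B_{1/2}$. To a solution on $B_1$ we assign its \emph{profile}, its \emph{distribution of values} and its \emph{defect}:
\[
  P(v)=\int\varphi\,d\mu_v,\qquad \sigma(I)=|\{y\in B_1:u(y)\in I\}|,\qquad e=\int P\,d\sigma .
\]
By~\eqref{eq:kinetic},
\begin{equation}\label{eq:profile}
  P'(v)=a(v)\cdot G(v),\qquad G(v)=-\int f(y,v)\nabla\varphi(y)\,dy,
\end{equation}
and $|G(v)-G(v')|\le C\sigma(I)$ whenever $v,v'$ lie in an interval $I$. For a normalized solution, $P$ is non-negative, vanishes outside $(-1,1)$ and has Lipschitz constant at most $C$. In particular,
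\begin{equation}\label{eq:basic}
  \sup P\le C,\qquad \int P\,dv\ge c\,(\sup P)^2,\qquad \sigma(\{P\ge\theta\})\le e/\theta\quad(\theta>0).
\end{equation}
The last inequality says that a solution with small defect rarely takes the values at which it dissipates.

\section{Doubling of variables with remainder}
\label{sec:doubling}

Kruzhkov's proof of the $L^1$ contraction principle~\cite{kruzhkov} discards two non-negative terms. They appear explicitly in Perthame's kinetic version of the argument~\cite{perthame}. We retain one of them and compare a solution with its own translates. What matters below is that the estimate does not depend on the shape of the kernel.

\begin{lemma}\label{lem:doubling}
Let $u$ be normalized and $0<T\le1/8$. Let $\rho\in C_c^\infty(B_T)$ be non-negative with integral one. Then
\[
  \int_{B_{1/2}}\int\rho(x-y)\,d\mu_{u(y)}(x)\,dy\le C\sup_{|h|\le T}\|u(\cdot+h)-u\|_{L^1(B_{3/4})}.
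\]
\end{lemma}

\begin{proof}
Choose a non-negative $\chi\in C_c^\infty(B_{3/4})$ with $\chi=1$ on $B_{5/8}$. The function $q(k,l)=\sgn(k-l)(A(k)-A(l))$ is symmetric, and $2\mu_v=-\dive q(u,v)$ by~\eqref{eq:mu}. For fixed $y$ and fixed $x$, respectively, this gives
\begin{align*}
  2\int\chi(x)\rho(x-y)\,d\mu_{u(y)}(x)&=\int q(u(x),u(y))\cdot\nabla_x\bigl(\chi(x)\rho(x-y)\bigr)\,dx,\\
  0&\le\int q(u(x),u(y))\cdot\chi(x)\nabla_y\rho(x-y)\,dy .
\end{align*}
Integrate the first line in $y$ and the second in $x$, and add. The derivatives of $\rho$ cancel. What remains on the right is $\iint q(u(x),u(y))\cdot\nabla\chi(x)\,\rho(x-y)\,dx\,dy$, and $|q(k,l)|\le C|k-l|$ for $|k|,|l|\le1$.
\end{proof}

To convert this into pointwise information we use an elementary covering argument.

\begin{lemma}\label{lem:covering}
Let $\nu_0,\nu$ be finite Borel measures on $\R^n$, let $X$ be an open ellipsoid centered at $0$, and let $t>0$. Then
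\[
  \nu_0\bigl(\{x:\nu_0(x+\tfrac12X)<t\,\nu(x+X)\}\bigr)\le5^nt\,\nu(\R^n).
\]
\end{lemma}

\begin{proof}
In this set choose a maximal family of points $x_i$ with $x_i-x_j\notin\frac12X$ for $i\ne j$. The sets $x_i+\frac12X$ cover it. The sets $x_i+\frac14X$ are disjoint, so no point lies in more than $5^n$ of the sets $x_i+X$. Now sum over $i$.
\end{proof}

\section{Properties of the kinetic function $f$}
\label{sec:properties}

Lemma~\ref{lem:doubling} is useful only together with a rate of compactness. The following estimate plays the role that the embedding theorem has in~\cite{hohage-ruegge}. It is a form of the averaging lemma of~\cite{dlm,lpt}. We include the proof because uniformity in the flux is essential.

Fix an even $\zeta\in C_c^\infty((-2,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Let $S_j$ be the Fourier multiplier in $x$ with symbol $\zeta(2^{-j}|\xi|)$.

\begin{lemma}\label{lem:averaging}
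There is $s=s(d)>0$ with the following property. Let the flux be admissible and let $g\in L^2$ satisfy $a\cdot\nabla g=\partial_vm_1+m_0$, where $m_0,m_1$ are finite measures and $g,m_0,m_1$ have compact support in $\R^n\times(-2,2)$. Then for every $j\ge0$ the function $\bar g=\int g\,dv$ can be written as $\bar g=S_j\bar g+g_1+g_2$ with
\[
  \|g_1\|_{L^2}\le C2^{-sj}\|g\|_{L^2},\qquad \|g_2\|_{L^1}\le C2^{-sj}(\|m_0\|+\|m_1\|).
\]
\end{lemma}

\begin{proof}
The vector fields in~\eqref{eq:commutators} span uniformly: $\max_{k\le d}|a^{(k)}(v)\cdot\xi|\ge c|\xi|$ for $|v|\le2$. For given $\xi\ne0$, we can thus divide $[-2,2]$ into at most $C$ intervals, on each of which one fixed derivative of $a\cdot\xi$ of order at most $d$ has modulus at least $c|\xi|$. The standard sublevel set estimate gives
\[
  |\{v\in[-2,2]:|a(v)\cdot\xi|\le\eta|\xi|\}|\le C\eta^{1/d}.
\]
Let $\beta(2^{-l}\xi)$ be the symbol of $S_{l+1}-S_l$, and put $\eta=2^{-l/(2n+6)}$. Split $(S_{l+1}-S_l)\bar g$ by inserting the factors $\zeta(a(v)\cdot\xi/(2^l\eta))$ and $1-\zeta(a(v)\cdot\xi/(2^l\eta))$ under the $v$-integral. By Cauchy--Schwarz, the first part has $L^2$ norm at most $C\eta^{1/(2d)}\|g\|_{L^2}$.

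In the second part we use the equation and integrate by parts in $v$. This applies to $m_0$ and $m_1$ the multipliers $2^{-l}p_v(2^{-l}\xi)$ and $-2^{-l}\partial_vp_v(2^{-l}\xi)$, where
\[
  p_v(\xi)=\beta(\xi)\,\frac{1-\zeta(a(v)\cdot\xi/\eta)}{i\,a(v)\cdot\xi}.
\]
Both $p_v$ and $\partial_vp_v$ are supported in a fixed annulus and have $C^{n+1}$ norm at most $C\eta^{-n-3}$. The kernels therefore have $L^1$ norm at most $C2^{-l}\eta^{-n-3}=C2^{-l/2}$. Summation over $l\ge j$ completes the proof.
\end{proof}

Now let $u$ be an entropy solution on $B_1$ with admissible flux. Let $M$ be a bound for $|A(u(x))-A(v)|$ with $x\in B_1$ and $|v|\le2$. For normalized solutions we can take $M=C$. By~\eqref{eq:mu}, for $0\le\chi\in C_c^\infty(B_1)$ and $|v|\le2$,
\begin{equation}\label{eq:mass}
  \int\chi\,d\mu_v\le M\|\nabla\chi\|_\infty\,|\{u>v\}\cap\supp\chi|,
\end{equation}
and the same holds with $\{u<v\}$. We shall apply Lemma~\ref{lem:averaging} to $g=\chi(x)\psi(v)f$, for which
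\begin{equation}\label{eq:localized}
  a\cdot\nabla g=\partial_v(\chi\psi m)-\chi\psi'm+(a\cdot\nabla\chi)\psi f .
\end{equation}

\begin{corollary}\label{cor:modulus}
Let $\alpha=s/(1+s)$ and $\bar u=\max(-1,\min(u,1))$. Then
\[
  \|\bar u(\cdot+h)-\bar u\|_{L^1(B_{3/4})}\le C_M|h|^\alpha\qquad\text{for }|h|\le1/8.
\]
\end{corollary}

\begin{proof}
Take $\chi=1$ on $B_{7/8}$ and $\psi=\zeta$. Then $|\bar u(x)-\bar u(y)|\le|\bar g(x)-\bar g(y)|$ on $B_{7/8}$, and $|\nabla S_j\bar g|\le C2^j$. By Lemma~\ref{lem:averaging}, \eqref{eq:mass} and~\eqref{eq:localized}, the norm in question is at most $C_M(2^{-sj}+2^j|h|)$. Optimize in $j$.
\end{proof}

The next statement is Silvestre's De Giorgi lemma~\cite{silvestre}, in a version that is local in $v$. By dilation, it applies on every ball contained in $B_1$.

\begin{lemma}\label{lem:degiorgi}
Let $N_1=2n/s$, $\delta>0$ and $[k,k+\delta]\subset[-1,1]$. If $|\{u>k\}\cap B_1|\le c_M\delta^{N_1}$, then $u\le k+\delta$ on $B_{1/2}$. If $|\{u<k+\delta\}\cap B_1|\le c_M\delta^{N_1}$, then $u\ge k$ on $B_{1/2}$.
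\end{lemma}

\begin{proof}
Put $k_i=k+\delta(1-2^{-i})$, $r_i=(1+2^{-i})/2$, $U_i=|\{u>k_i\}\cap B_{r_i}|$ and $L=2^i/\delta$. Choose a cutoff $\chi\in C_c^\infty(B_{r_i})$ equal to $1$ on $B_{r_{i+1}}$, with $|\nabla\chi|\le C2^i$. Choose $\psi\ge0$ supported in $(k_i,k_{i+1})$ with $\int\psi=1$, $\psi\le CL$ and $|\psi'|\le CL^2$. Then $\|g\|_{L^2}^2\le CLU_i$, and by~\eqref{eq:mass} the measures in~\eqref{eq:localized} have mass at most $C_ML^2U_i$.

Since $\|\bar g\|_{L^1}\le U_i$ is small, we can choose $j\ge0$ with $2^{-j}\le CU_i^{1/n}$ and $|S_j\bar g|\le1/2$. On the set defining $U_{i+1}$ we have $\bar g=1$, hence $|g_1|+|g_2|\ge1/2$. Chebyshev's inequality gives
\[
  U_{i+1}\le C_M4^i\delta^{-2}U_i^{1+s/n}.
\]
Thus $U_i\to0$ if $U_0\le c_M\delta^{2n/s}$. The second assertion follows in the same way from $1-f$.
\end{proof}

Without dissipation, $f$ is constant along characteristics and monotone in $v$. Alternating between the two motions, which is the finite form of~\eqref{eq:commutators}, connects any two points of a box $X_{c,\lambda}$.

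\begin{lemma}\label{lem:drop}
There is a dyadic $c_0=c_0(d)<1$ such that for every $M$ and every dyadic $\lambda_*$ there is $\kappa>0$ with the following property. If $0\in\supp\mu_0$ and $m(B_1\times[-1,1])\le\kappa$, then
\[
  |u|\le\lambda\quad\text{on }X_{c_0,\lambda}\qquad\text{for all dyadic }\lambda\in[\lambda_*,1].
\]
\end{lemma}

\begin{proof}
Otherwise there are solutions $u_i$ with $\kappa_i\to0$ that violate the conclusion for one fixed $\lambda$. By Corollary~\ref{cor:modulus} we may assume that $\bar u_i\to u_\infty$ in $L^1(B_{1/2})$. We may also assume that the functions $a_i$ converge uniformly on $[-2,2]$ to some $a$. For almost every $v\in(-1,1)$, the function $f_\infty(\cdot,v)=\one_{u_\infty>v}$ then satisfies $a(v)\cdot\nabla f_\infty=0$ in $B_{1/2}$.

Choose such levels $\lambda/2>v_0>\dots>v_d>\lambda/4$ with mutual distances at least $c\lambda$. The vectors $D_\lambda^{-1}a(v_j)=\gamma(v_j/\lambda)+O(\varepsilon_0)$ form a basis with inverse bounded by $C$. Hence for $x,x'\in X:=X_{2c_0,\lambda}$ we have $x'=x+\sum_jt_ja(v_j)$ with $|t_j|\le Cc_0$. The corresponding polygonal path stays in $B_{1/2}$ if $c_0$ is small in terms of $d$. Transport along its segments and lower the level at each corner. By Fubini's theorem,
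\[
  f_\infty(x,v_0)\le f_\infty(x',v_d)\qquad\text{for almost all }(x,x')\in X\times X.
\]
If $u_\infty>\lambda/2$ on a subset of $X$ of positive measure, it follows that $u_\infty>\lambda/4$ almost everywhere in $X$. Lemma~\ref{lem:degiorgi} then gives $u_i\ge\lambda/8$ near the origin for large $i$. This is impossible, since the origin lies in the support of the measure $\mu_0$ of $u_i$. Negative levels are treated alike, so $|u_\infty|\le\lambda/2$ on $X$. Applying Lemma~\ref{lem:degiorgi} on finitely many balls, we get $|u_i|\le\lambda$ on $X_{c_0,\lambda}$ for large $i$, a contradiction.
\end{proof}

On a range of levels where $\partial_vf=0$, equations~\eqref{eq:kinetic} and~\eqref{eq:commutators} give $a^{(k)}\cdot\nabla f=\partial_v^{k+1}m$ for all $k\le d$. The dissipation then controls the whole gradient of $f$. The last lemma of this section makes this quantitative.

\begin{lemma}\label{lem:gap}
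There are $N,\delta_0>0$, depending only on $d$, such that every normalized solution with $0\in\supp\mu_0$ satisfies
\[
  \sigma((-\delta,\delta))+\sup_{|v|<\delta}P(v)\ge2\delta^N\qquad\text{for }0<\delta\le\delta_0 .
\]
\end{lemma}

\begin{proof}
Write $I=(-\delta,\delta)$ and denote the left-hand side by $\Theta$. Both $\{u>-\delta/2\}$ and $\{u<\delta/2\}$ have measure at least $c\delta^{N_1}$ in $B_{1/4}$, since otherwise Lemma~\ref{lem:degiorgi} would make $\mu_0$ vanish near the origin. We may assume that $\sigma(I)$ is less than half of this bound. Then $\{u\ge\delta\}$ and $\{u\le-\delta\}$ both have measure at least $c\delta^{N_1}$ in $B_{1/4}$. Thus $U=\int_If\,dv$ satisfies
\[
  \inf_{k\in\R}\|U-k\|_{L^1(B_{1/4})}\ge c\delta^{N_1+1}.
\]
Let $\rho_h$ be a standard mollifier of radius $h=c\delta^{(N_1+1)/\alpha}$. Since $U$ is a $1$-Lipschitz function of $u$, Corollary~\ref{cor:modulus} shows that $U*\rho_h$ satisfies the same bound with a smaller $c$. Hence
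\begin{equation}\label{eq:gradient-lower}
  \sup_{B_{1/4}}|\nabla(U*\rho_h)|\ge c\delta^{N_1+1}.
\end{equation}

For $y\in B_{1/4}$ put $P^y(v)=(\mu_v*\rho_h)(y)$ and $G^y(v)=\nabla(f(\cdot,v)*\rho_h)(y)$. Then $(P^y)'=a\cdot G^y$, and for $v\in I$,
\[
  0\le P^y(v)\le Ch^{-n}\Theta,\qquad |G^y(v)-G^y(0)|\le Ch^{-n-1}\Theta .
\]
The Gram matrix $\Gamma=\int a_\delta(w)a_\delta(w)^T\zeta(2w)\,dw$ has inverse bounded by $C$. Define
\[
  b(v)=\delta^{-1}\zeta(2v/\delta)\,D_\delta^{-1}\Gamma^{-1}a_\delta(v/\delta).
\]
This function is supported in $I$, and $\int b\,a^T\,dv$ is the identity matrix. Moreover $\|b\|_{L^1}+\|b'\|_{L^1}\le C\delta^{-n}$. Therefore
\[
  G^y(0)=-\int b'\,P^y\,dv+\int b\;a\cdot\bigl(G^y(0)-G^y(v)\bigr)\,dv
\]
has modulus at most $C\delta^{-n}h^{-n-1}\Theta$. The same bound follows for $\nabla(U*\rho_h)(y)=\int_IG^y\,dv$. Comparison with~\eqref{eq:gradient-lower} shows that $\Theta$ is bounded below by a fixed power of $\delta$.
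\end{proof}

\section{Concentration of the dissipation}
\label{sec:concentration}

Since $\mu=\int\mu_v\,dv$, it is enough to study one level $v_0$ with $W(v_0)\ne0$. As explained in \S\ref{sec:kinetic}, we may assume that $v_0=0$ and that the flux is admissible. At a point $x\in\supp\mu_0\setminus J$, the dissipation of $u_{x,r,1}$ in $B_1$ tends to zero with $r$. By Lemma~\ref{lem:drop} with $\lambda_*=1$, we have $|u|\le1$ near $x$. So $\supp\mu_0\setminus J$ is covered by countably many balls $x+B_{r/4}$ for which $u_{x,r,1}$ is normalized. \emph{It therefore suffices to consider a normalized solution $u$ and $\mu_0$-almost all points of $B_{1/4}$.}

\begin{lemma}\label{lem:typical}
For $\mu_0$-almost every $x\in B_{1/4}$ and every $\varepsilon>0$, the following holds for all sufficiently small dyadic $T$ and all dyadic $\lambda\in[T^2,1]$. The profile $P$, the kinetic measure $\tilde m$ and the defect $e$ of $u_{x,T,\lambda}$ satisfy
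\begin{equation}\label{eq:typical}
  P(0)\ge c\,T^{1+\varepsilon}/\lambda,\qquad
  P(0)\ge T^\varepsilon\,\tilde m(B_1\times[-1,1]),\qquad
  e\le CT^{\alpha/2}P(0).
\end{equation}
\end{lemma}

\begin{proof}
Let $T\le1/32$ and $X=X_{T,\lambda}$. Choose a smooth kernel $\rho\ge0$ of integral one, supported in $4X$, with $\rho\ge c/|X|$ on $2X$. On $B_{1/2}$ consider the measures
\[
  \nu_1=dy,\qquad \nu_2=\int_{-1}^1\mu_{\lambda w}\,dw,\qquad
  \nu_3=\Bigl(\int\rho(z-y)\,d\mu_{u(y)}(z)\Bigr)\,dy .
\]
The first two have mass at most $C$. The third has mass at most $CT^\alpha$, by Lemma~\ref{lem:doubling} and Corollary~\ref{cor:modulus}. Apply Lemma~\ref{lem:covering} with $\nu_0$ the restriction of $\mu_0$ to $B_{1/2}$. For $x\in B_{1/4}$ outside a set of $\mu_0$-measure $C(T^\varepsilon+T^{\alpha/2})$, we obtain
\[
  \mu_0(x+\tfrac12X)\ge\max\bigl\{T^\varepsilon\nu_1(x+X),\ T^\varepsilon\nu_2(x+X),\ T^{-\alpha/2}\nu_3(x+X)\bigr\}.
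\]
Divide by the factor $Z$ in~\eqref{eq:scaling}. The left-hand side is then at most $P(0)$. On the right, we have $\nu_1(x+X)/Z=|B_1|T/\lambda$ and $\nu_2(x+X)/Z=\tilde m(B_1\times[-1,1])$. Since $x+X\subset y+2X$ for $y\in x+X$, we also have
\[
  e\le\frac{|B_1|}{Z|X|}\int_{x+X}\mu_{u(y)}(x+X)\,dy\le\frac{C}{Z}\,\nu_3(x+X).
\]
This gives~\eqref{eq:typical}. For each $T$ there are at most $C\log(1/T)$ values of $\lambda$, so the measures of the exceptional sets are summable. The Borel--Cantelli lemma, applied for a sequence of $\varepsilon$ tending to zero, finishes the proof.
\end{proof}

We call $x\in B_{1/4}\cap\supp\mu_0$ \emph{typical} if it has the property in Lemma~\ref{lem:typical}. At such a point we next find scales on which the amplitude is controlled and the dissipation is substantial.

\begin{lemma}\label{lem:scales}
Let $x$ be typical and $\varepsilon>0$. There are arbitrarily small dyadic $T$, each with a dyadic $\lambda\in[T^2,1]$, such that
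\begin{enumerate}
\item[(i)] the profile of $u_{x,T,\lambda}$ satisfies $P(0)\ge T^{2\varepsilon}$;
\item[(ii)] for every dyadic $\tau\le T$, the solution $u_{x,\tau,\lambda}$ is normalized and satisfies $e\le C\tau^{\alpha/2}$ and $P(0)\ge\tau^\varepsilon\int P\,dv$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda(T)$ be the smallest dyadic number such that $u_{x,T,\lambda}$ is normalized for all dyadic $\lambda\in[\Lambda(T),1]$. The first inequality in~\eqref{eq:typical}, with exponent $\varepsilon=1/2$, gives $P(0)\ge cT^{-1/2}$ at $\lambda=T^2$. By~\eqref{eq:basic}, this solution is not normalized when $T$ is small. So $\Lambda(T)$ is well defined and $\Lambda(T)>T^2$.

Let $\kappa$ be the constant of Lemma~\ref{lem:drop} for normalized solutions and $\lambda_*=c_0^3$. If $u_{x,T,\Lambda(T)}$ satisfies $\tilde m(B_1\times[-1,1])\le\kappa$, that lemma gives $\Lambda(c_0T)\le c_0^3\Lambda(T)$. This cannot happen at $T=c_0^k$ for all large $k$, because $\Lambda(c_0^k)>c_0^{2k}$. Hence $\tilde m(B_1\times[-1,1])>\kappa$ for arbitrarily small $T$. For these we take $\lambda=\Lambda(T)$. Now (i) and (ii) follow from~\eqref{eq:typical} and~\eqref{eq:basic}, since $\lambda\ge\tau^2$ and $X_{\tau,\lambda}\subset X_{T,\lambda}$.
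\end{proof}

By~\eqref{eq:scaling}, lower bounds for the profile $P$ of $u_{x,\tau,\lambda}$ carry over to $\mu$ in the form
\begin{equation}\label{eq:back}
  \mu(x+B_\tau)\ge\lambda^2\det D_\lambda\;\tau^d\int P\,dv .
\end{equation}

\begin{theorem}\label{thm:dimension}
Let $d\ge1$ and let $A\in C^{d+2}$ satisfy~\eqref{eq:W}. The dissipation measure of every bounded entropy solution is concentrated on a Borel subset of $\R^{1+d}$ of Hausdorff dimension at most $d$. In particular, it is singular with respect to Lebesgue measure.
\end{theorem}

\begin{proof}
Let $\Sigma$ be the set of points $x$ such that $\limsup_{r\to0}r^{-d-\eta}\mu(x+B_r)>0$ for every $\eta>0$. It contains $J$, it is unaffected by our changes of variables, and it has dimension at most $d$ by the Vitali covering lemma. It suffices to show that every typical point $x$ lies in $\Sigma$.

Fix an integer $l$, let $\varepsilon$ be small in terms of $l$ and $d$, and take $(T,\lambda)$ from Lemma~\ref{lem:scales} with $T$ small. Put $\vartheta=\alpha/(4n)$ and $\tau_0=T$, and let $\tau_{j+1}$ be the largest dyadic number not exceeding $\tau_j^{1+\vartheta}$. Let $P_j$ and $\sigma_j$ belong to $u_{x,\tau_j,\lambda}$. We claim that
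\[
  P_j(0)\ge T^{C_j\varepsilon}\qquad(0\le j\le l),
\]
with $C_j$ depending only on $j$ and $d$. This holds for $j=0$ with $C_0=2$.

Assume it for some $j<l$, and put $\delta=T^{2C_j\varepsilon}$ and $I=(-\delta,\delta)$. Since $P_j$ is Lipschitz and $P_j(0)\ge\delta^{1/2}$, we have $P_j\ge\delta$ on $I$. By~\eqref{eq:basic} and Lemma~\ref{lem:scales}(ii),
\[
  \sigma_{j+1}(I)\le(\tau_j/\tau_{j+1})^n\sigma_j(I)\le C\tau_j^{\alpha/4}\delta^{-1}\le\delta^N,
\]
provided that $2C_j(N+1)\varepsilon<\alpha/4$ and $T$ is small. Lemma~\ref{lem:gap} gives $\sup P_{j+1}\ge\delta^N$. Using~\eqref{eq:basic} and Lemma~\ref{lem:scales}(ii) again, we get $P_{j+1}(0)\ge c\tau_{j+1}^\varepsilon\delta^{2N}$. This proves the claim.

Consequently $\int P_l\,dv\ge cT^{2C_l\varepsilon}\ge T$. From~\eqref{eq:back}, $\lambda\ge T^2$ and $\tau_l\le T^{(1+\vartheta)^l}$ we obtain
\[
  \mu(x+B_{\tau_l})\ge\tau_l^d\,T^{d^2+d+5}\ge\tau_l^{\,d+\eta_l},\qquad \eta_l=(d^2+d+5)(1+\vartheta)^{-l}.
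\]
Here $\tau_l$ can be arbitrarily small, and $\eta_l\to0$ as $l\to\infty$.
\end{proof}

In this proof the gap $I$ shrinks considerably at every step. In two space dimensions the loss can be made summable. The reason is that on a gap the profile is essentially a cubic polynomial. A non-negative cubic that vanishes at both ends of an interval, but not identically, has no zero in between.

\begin{lemma}\label{lem:shape}
Let $d=2$. There is $c_1>0$ with the following property. Let $u$ be normalized, $0<t<b<1$, $0<H\le1$ and $0<\theta\le c_1t^3H$. If
\[
  \sigma((-b,b))\le\theta^2,\qquad e\le\theta^2,\qquad \sup_{|v|<b}P(v)\ge H,
\]
then $P\ge c\,t^3H$ on $[-b+t,\,b-t]$.
\end{lemma}

\begin{proof}
Let $q\le1$ be the smallest number $\ge b$ with $P(q)\le\theta$, and let $p\ge-1$ be the largest number $\le-b$ with $P(p)\le\theta$. By~\eqref{eq:basic}, $\sigma((p,q))\le\theta^2+e/\theta\le2\theta$. Hence~\eqref{eq:profile} shows that $P=Q+O(\theta)$ on $[p,q]$, where
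\[
  Q(v)=P(0)+G(0)\cdot(A(v)-A(0)).
\]
In particular, $Q(p)$ and $Q(q)$ are $O(\theta)$.

Consider the second divided differences $h_i(v)=A_i[p,q,v]$ for $i=1,2$. By admissibility,
\[
  h_1=\tfrac12+O(\varepsilon_0),\qquad h_1'=O(\varepsilon_0),\qquad h_2=O(1),\qquad h_2'=\tfrac13+O(\varepsilon_0).
\]
So $z=h_2/h_1$ satisfies $c\le z'\le C$. Since $A_0$ is linear, Newton's interpolation formula for $Q$ gives an affine function $\ell$ with
\begin{equation}\label{eq:cubic}
  P(v)=(v-p)(q-v)\,h_1(v)\,\ell(z(v))+O(\theta)\qquad\text{on }[p,q].
\end{equation}
Choose $v_1\in(-b,b)$ with $P(v_1)\ge H/2$. Then $\ell(z(v_1))\ge cH$. Given $|v|\le b-t$, put $v_2=v+t/2$ if $v\ge v_1$ and $v_2=v-t/2$ otherwise. Since $P(v_2)\ge0$, \eqref{eq:cubic} gives $\ell(z(v_2))\ge-C\theta/t^2$. The number $z(v)$ is a convex combination of $z(v_1)$ and $z(v_2)$ in which $z(v_1)$ has weight at least $ct$. For small $c_1$ it follows that
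\[
  \ell(z(v))\ge ctH-C\theta/t^2\ge\tfrac12ctH .
\]
Insert this into~\eqref{eq:cubic} and use $(v-p)(q-v)\ge t^2$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $d=2$, $A\in C^4$, and let $u$ be a bounded entropy solution. Then $\mu_v(\Omega\setminus J)=0$ for every $v$ with $W(v)\ne0$. In particular, if~\eqref{eq:W} holds, the dissipation measure is concentrated on the jump set:
\[
  \mu(\Omega\setminus J)=0 .
\]
\end{theorem}

\begin{proof}
We show that every typical point $x$ lies in $J$. Put $N'=3N+21$ and $\beta=\alpha/18$, and fix $\varepsilon>0$ with $4\varepsilon N'<\alpha/2$. Take $(T,\lambda)$ from Lemma~\ref{lem:scales} with $T$ small, and put $\delta=T^{4\varepsilon}$. For dyadic $r$ let $P_r,\sigma_r,e_r$ belong to the normalized solution $u_{x,rT,\lambda}$. Then
\begin{equation}\label{eq:start}
  P_1(0)\ge\delta^{1/2},\qquad e_r\le\delta^{N'}r^{9\beta}\quad\text{for all dyadic }r .
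\end{equation}
Define
\[
  t_r=\delta^2r^\beta,\qquad \theta_r=\delta^{N+1}t_r^3,\qquad b_1=2\delta,\qquad b_{r/2}=b_r-t_r,\qquad I_r=(-b_r,b_r).
\]
For small $\delta$ the sum of all $t_r$ is at most $\delta$, so $b_r\ge\delta$ throughout. We prove by induction that
\begin{equation}\label{eq:induction}
  \sigma_r(I_r)\le\tfrac18\theta_r^2=\tfrac18\delta^{2N+14}r^{6\beta}.
\end{equation}
Since $P_1$ is Lipschitz, \eqref{eq:start} gives $P_1\ge\delta$ on $I_1$. Thus $\sigma_1(I_1)\le\delta^{N'-1}$, which implies~\eqref{eq:induction} for $r=1$.

Assume~\eqref{eq:induction} for some $r$. Then $\sigma_{r/2}(I_r)\le8\sigma_r(I_r)\le\theta_r^2\le\delta^N$, and Lemma~\ref{lem:gap} gives
\begin{equation}\label{eq:density}
  \sup_{|v|<\delta}P_{r/2}(v)\ge\delta^N .
\end{equation}
Moreover $e_{r/2}\le\theta_r^2$. If $\delta\le c_1$, Lemma~\ref{lem:shape} applies with $b=b_r$, $t=t_r$, $\theta=\theta_r$ and $H=\delta^N$. It shows that $P_{r/2}\ge c\delta^{N+6}r^{3\beta}$ on $I_{r/2}$. By~\eqref{eq:basic} and~\eqref{eq:start},
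\[
  \sigma_{r/2}(I_{r/2})\le C\delta^{N'-N-6}r^{6\beta}=C\delta^{2N+15}r^{6\beta}\le\tfrac18\theta_{r/2}^2
\]
for small $\delta$. This closes the induction.

Hence~\eqref{eq:density} holds for every dyadic $r$, with $T$, $\lambda$ and $\delta$ fixed. By~\eqref{eq:basic} and~\eqref{eq:back},
\[
  (rT)^{-2}\mu(x+B_{rT})\ge c\,\lambda^5\delta^{2N}\qquad\text{for all dyadic }r\le1/2 .
\]
Thus $x\in J$.
\end{proof}

As a consequence, the entropy production is given by the same formula as for solutions of bounded variation.

\begin{corollary}\label{cor:chain}
Let $d=2$ and assume~\eqref{eq:W}. Let $\xi$ be the unit normal of $J$ pointing to the side of $u^+$. For every $\eta\in C^2(\R)$ and every $\Phi$ with $\Phi'=\eta'a$,
\[
  \dive\Phi(u)=\bigl(\Phi(u^+)-\Phi(u^-)\bigr)\cdot\xi\;\Haus^2|_J .
\]
In particular, a solution with $\Haus^2(J)=0$ conserves all entropies.
\end{corollary}

\begin{proof}
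We have $\dive\Phi(u)=-\int\eta''(v)\mu_v\,dv$, which is concentrated on $J$ by Theorem~\ref{thm:main}. Its restriction to $J$ is given by the stated expression, by the structure theorem of~\cite{dow}.
\end{proof}

\section{Examples}
\label{sec:examples}

The standard example is the multi-dimensional Burgers flux
\[
  A(v)=\bigl(v,\,v^2/2,\,\dots,\,v^{d+1}/(d+1)\bigr).
\]
Its Wronskian is a non-zero constant. For $d=2$, every single measure $\mu_v$ is therefore concentrated on $J$.

Some assumption of nonlinearity in all directions is necessary. Take $A(v)=(v,v^2/2,0)$ and a continuous function $g$. Let $u=1$ for $x_1<g(x_2)$ and $u=-1$ for $x_1>g(x_2)$. This is an entropy solution, and $\mu$ is a multiple of the image of $dx_0\,dx_2$ under the map $(x_0,x_2)\mapsto(x_0,g(x_2),x_2)$. If $g$ is a Brownian path, the measure on its graph has locally finite Riesz energy of every order below $3/2$. Then $\mu$ vanishes on all sets of dimension less than $5/2$, and the conclusions of both theorems fail.

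Finally, Lemma~\ref{lem:shape} is special to low dimensions. For the Burgers flux with $d=3$ and $\xi=(0,-2,0,4)$, we have $\xi\cdot A(v)=v^4-v^2$. The function $u=-\sgn(\xi\cdot x)$ is an entropy solution. It has zero defect and takes no values in $(-1,1)$, but its profile is a multiple of $v^2(1-v^2)$ and vanishes at $v=0$. Accordingly, this shock can split: inserting a slab of any thickness on which $u=0$ gives another entropy solution.

\section{Discussion}

We have shown that in two space dimensions all entropy is dissipated at shocks, and that in any dimension the dissipation lives on a set of codimension one. The commutators of the transport derivative with $\partial_v$ enter in three places. They give the rate of compactness that makes Kruzhkov's remainder summable over scales, they determine the boxes on which the amplitude can be normalized, and they force a shock-like density wherever the solution leaves a gap.

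For $d\ge3$ we have not proved concentration on $J$. The last example shows the obstacle. A gap can be divided at an interior zero of the profile, and our estimates do not exclude that this happens infinitely often along a very sparse sequence of scales. Theorem~\ref{thm:dimension} shows that such a process cannot raise the dimension of the dissipation.

The sign of the measures $\mu_v$ is essential in Lemma~\ref{lem:doubling}. The method therefore does not extend directly to weak solutions whose entropy production is only a signed measure. Nor does it cover fluxes that are genuinely nonlinear in the qualitative sense of~\cite{dow} but whose Wronskian vanishes on a set of positive measure. For those, it controls only the levels at which $W\ne0$.

\end{document}
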